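\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Res}{Res}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Om}{\varOmega_{\textup{out}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\dw}{d_\infty}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Broadband cloaking at bounded wave speed]{Concentration and homogenization in networks of pipes: broadband acoustic cloaking at bounded wave speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
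We study cloaking for the three-dimensional acoustic system in the time domain. In cloaks obtained by a change of variables, the wave speed diverges as the error tends to zero. We prove that this divergence can be avoided. A network of rigid pipes, filled with one fixed homogeneous isotropic fluid, hides an obstacle from every incident wave of finite energy, uniformly in time, with an error which vanishes as the network is refined. Our conditions on the sound speed and on the compressibility of the fluid are also necessary, up to absolute constants. The pipes are concentrated on a many-sheeted covering of the cubic lattice, which is then homogenized.

\medskip
\textsc{AMS-MSC:} 35B27, 35L05, 35R30, 76Q05
\end{abstract}

\maketitle

\section{Introduction}

Composite materials with a designed microstructure make it possible to steer waves around an object. This has motivated a large amount of work on cloaking, with applications to sonar, noise control and imaging. A device intended for pulses must restore the whole wave, including its time of arrival, over a wide band of frequencies and for all directions of incidence.

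The standard construction is the change of variables of \cite{GLU,PSS}, whose acoustic versions are discussed in \cite{CC,No}. In its regularized form, a ball of radius $\eps$ is blown up to the size of the hidden region. The error then tends to zero with $\eps$, both at a fixed frequency \cite{KOVW} and in the time domain \cite{NV}. However, the largest wave speed of the transformed medium equals the norm of the Jacobian matrix of the map. It is therefore at least of order $1/\eps$. Approximation by isotropic composites \cite{GKLU} does not remove this divergence, because an effective tensor is bounded by the arithmetic mean of the phases. Multilayer coatings \cite{AKLL} (see also \cite{GL}) give a better power of $\eps$ in the error, but retain the blow-up. Behind the difficulty is a topological fact: a ball cannot be retracted continuously onto a shell.

Several ways around infinite speeds have been proposed. The non-Euclidean devices of \cite{LT,PTL} restore the rays, but delay them. The scheme of \cite{Mi} treats pulses, but uses sensors and active sources. The transmission-line networks of \cite{Al} hide objects which fit between the lines. In the opposite direction, causality and passivity are known to limit broadband electromagnetic cloaking \cite{CMW,Mi}. For sound, a cloak may well be faster than its surroundings, and the following question has remained open, as far as we know.

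\smallskip
\emph{Can a passive device hide a solid region from all waves, with arbitrarily small error, while its wave speed stays bounded?}
\smallskip

In this paper we give a positive answer in dimension three. In fact, no material parameter has to vary with the accuracy. The device is a rigid shell, as thin as we like, crossed by pipes which contain one fixed fluid. If the shell has relative thickness $\delta$, it suffices that the sound speed $c$ and the compressibility $\beta$ of the fluid, relative to the surrounding medium, satisfy $c\ge c_*$ and $\beta\delta\ge\beta_*$, for two absolute constants. We also show that $c>1$ and $\beta\delta\ge1/3$ are necessary.

The method comes from the work of Amar, Andreucci, Gianni and Timofte \cite{AAGT} on electrical conduction. They consider membranes for which the product of coefficient and thickness is kept fixed. By means of functions which are constant across the membranes, they concentrate them into a tangential operator. Homogenization turns this operator into a bulk term, which survives or vanishes according to the way the membranes are connected. We follow the same two steps, with pipes in place of membranes and with a prescribed product of coefficient and cross-section. After concentration, the equations depend on the lengths, weights and connections of the pipes, and no longer on their position. We can therefore connect the pipes so that they homogenize to the fluid filling a whole cube, and yet place all of them near its boundary.

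A single cubic lattice cannot be moved in this way without stretching some edges enormously. The new point is that a covering of the lattice with many sheets can. We obtain it from a Lipschitz retraction of the cube onto a shell, whose values are probability measures. Measure-valued retractions are known in the theory of Lipschitz extensions \cite{LN,Oh}; here we need one which controls the largest displacement, rather than the mean one. To lay out the pipes we adapt the wiring scheme of Kolmogorov and Barzdin \cite{KB}. The reduction of thin Neumann domains to graphs is classical \cite{KZ}, and we prove the quantitative form we need.

Section \ref{s:prel} contains the setting and the statements. The network is built in Section \ref{s:net}. Section \ref{s:conc} deals with the concentration and Section \ref{s:hom} with the homogenization, which completes the proof of the main theorem. In Section \ref{s:other} we prove the necessary conditions and replace the rigid walls with penetrable ones.

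\section{Preliminaries}\label{s:prel}

Throughout the paper, $\gamma$ denotes a positive absolute constant, which may change from line to line.

\subsection{Transport distance and fields with given flux}
For compactly supported probability measures $\mu,\mu'$ on $\R^3$, let $\dw(\mu,\mu')$ be the least $r$ such that some coupling of $\mu$ and $\mu'$ is supported in $\{|y-y'|\le r\}$. This is the $\infty$-Wasserstein distance. If $\dw(\mu,\mu')\le r$ and $A^r$ is the closed $r$-neighborhood of a Borel set $A$, then
\begin{equation}\label{eq:nbhd}
\mu(A)\le\mu'(A^r)\,.
\end{equation}

A \emph{box} is a rectangular parallelepiped with edges parallel to the axes.

\begin{lemma}\label{l:flux}
Let $B$ be a box with sides between $r$ and $100r$, and let $g\in L^2(\partial B)$ have zero mean. There is a divergence-free field $z\in L^2(B)^3$, depending linearly on $g$, with outer normal trace $g$ and
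$\norm{z}^2_{L^2(B)}\le\gamma r\norm{g}^2_{L^2(\partial B)}$.
\end{lemma}

\begin{proof}
Take $z=\nabla\phi$, where $\phi$ is the harmonic function with zero mean and Neumann datum $g$. Then $\norm{z}^2=\int_{\partial B}g\phi$. The trace and Poincar\'e inequalities give $\norm{\phi}^2_{L^2(\partial B)}\le\gamma r\norm{z}^2$.
\end{proof}

\subsection{Geometrical setting}
Fix $\delta\in(0,1)$ and set
\[
Q=(-1,1)^3\,,\qquad K=[-1+\delta,1-\delta]^3\,,\qquad \Om=\R^3\setminus\overline Q\,.
\]
The cube $K$ is the hidden region; after a change of units it can contain any bounded object. The device occupies the shell $Q\setminus K$.

A \emph{labyrinth} is an open set $D\supset\Om$ whose closure does not meet $K$. We write $G=D\cap Q$ and regard the complement of $D$ as rigid. The density $\rho_D$ and the compressibility $\beta_D$ equal $1$ in $\Om$. In $G$ they equal two positive constants $\rho$ and $\beta$. The sound speed is thus $1$ in $\Om$ and
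\[
c=(\rho\beta)^{-1/2}\qquad\text{in $G$.}
\]

\subsection{Setting of the problem}
The pressure $p$ and the velocity $v$ in a labyrinth satisfy
\begin{equation}\label{eq:ac}
\beta_D\,\partial_tp+\Div v=0\,,\qquad \rho_D\,\partial_tv+\nabla p=0\,,\qquad\text{in $D\times\R$,}
\end{equation}
with zero normal velocity on $\partial D$, in the sense that
\begin{equation}\label{eq:wall}
\int_D(v\cdot\nabla\phi+\phi\Div v)\di x=0\qquad\text{for all $\phi\in H^1(D)$.}
\end{equation}
For $W=(p,v)$, let $\norm{W}_D^2=\int_D(\beta_Dp^2+\rho_D|v|^2)\di x$. Consider the operator $W\mapsto-(\beta_D^{-1}\Div v,\rho_D^{-1}\nabla p)$, defined for $p\in H^1(D)$ and for $v\in H(\Div;D)$ satisfying \eqref{eq:wall}. It is skew-adjoint in this norm, since \eqref{eq:wall} describes the adjoint of the gradient. Hence \eqref{eq:ac} is solved by a unitary group.

For a time-dependent pair $W=(p,v)$ and $O\subset D$, define the residual
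\[
\Res(W;O)^2=\int_O\Big(\frac{|\beta_D\partial_tp+\Div v|^2}{\beta_D}+\frac{|\rho_D\partial_tv+\nabla p|^2}{\rho_D}\Big)\di x\,.
\]
Suppose that $\widetilde W$ is of class $C^1$ in time with values in $L^2$, and continuous with values in the domain of the operator. If $W_D$ is the solution with initial datum $\widetilde W(0)$, Duhamel's formula gives
\begin{equation}\label{eq:duh}
\sup_{t\in\R}\norm{W_D(t)-\widetilde W(t)}_D\le\int_\R\Res(\widetilde W;D)\di t\,.
\end{equation}

Initial data $W^0\in L^2(\Om)^4$ are always extended by zero. The \emph{free wave} $W=(p,v)$ is the solution with datum $W^0$ in the whole of $\R^3$, with unit coefficients.

\begin{defin}
A sequence of labyrinths $D_h$, $h\to0$, all filled with the same fluid $(\rho,\beta)$, is a \emph{cloak} if, for every $W^0\in L^2(\Om)^4$, the solutions $W_h$ in $D_h$ satisfy
\begin{equation}\label{eq:cloak}
\lim_{h\to0}\ \sup_{t\in\R}\norm{W_h(t)-W(t)}_{L^2(\Om)}=0\,.
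\end{equation}
\end{defin}

When $W^0\in C_c^\infty(\Om)^4$, let $\Theta(t)$ be the maximum over $\overline Q$ of the moduli of all the first and second order space--time derivatives of the free pressure at time $t$. Since $p$ solves the wave equation, $\Theta$ has compact support, by Huygens' principle.

We can now state our main result.

\begin{thm}\label{t:main}
There are absolute constants $c_*,\beta_*\ge1$ with the following property. If $\delta\in(0,1)$ and
\begin{equation}\label{eq:cond}
c\ge c_*\,,\qquad \beta\ge\beta_*/\delta\,,
\end{equation}
then there exists a cloak $D_h$, in which every $D_h\cap Q$ is made of finitely many boxes. Moreover, for every $W^0\in C_c^\infty(\Om)^4$,
\begin{equation}\label{eq:rate}
\sup_{t\in\R}\norm{W_h(t)-W(t)}_{L^2(\Om)}\le\gamma\sqrt{h/\rho}\int_\R\Theta(t)\di t\,.
\end{equation}
\end{thm}

Conditions \eqref{eq:cond} are optimal up to the values of the constants.

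\begin{thm}\label{t:nec}
If a cloak exists, then
\[
c\ge\sqrt{1+(1-\delta)^2}\qquad\text{and}\qquad\beta\ge\frac1{3\delta}\,.
\]
\end{thm}

Perfectly rigid walls are not essential for the bound on the speed.

\begin{thm}\label{t:pen}
Let $D_h$ be the cloak constructed for Theorem \ref{t:main}. There are numbers $\eps_h>0$ with the following property. Fill $Q\setminus(D_h\cup K)$ with a medium of density $1/\eps_h$ and compressibility $\eps_h$, whose sound speed is $1$. Fill $K$ with any measurable density and compressibility which are bounded above and away from zero. Then the solutions in $\R^3$ satisfy \eqref{eq:cloak}, and their energy in $K$ tends to zero uniformly in time. Both limits are uniform with respect to the medium in $K$.
\end{thm}

\begin{remark}
The constants produced by the proof are large and we do not try to optimize them. The results concern waves of finite energy. We claim no estimate at an individual real frequency, where the pipes may resonate. The construction needs pipes which pass over one another, so it does not apply in the plane.
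\end{remark}

\section{Construction of the network}\label{s:net}

\subsection{A retraction with values in the probability measures}
We write $|x|_\infty=\max_i|x_i|$.

\begin{lemma}\label{l:retr}
There are an absolute constant $\Lambda_0$ and probability measures $\mu_x$, $x\in\overline Q$, supported in $\{1-\delta/2\le|y|_\infty\le1\}$, such that:
\begin{enumerate}
\item[(i)] $\mu_x$ is the Dirac mass at $x$, if $x\in\partial Q$;
\item[(ii)] $\dw(\mu_x,\mu_{x'})\le\Lambda_0|x-x'|$;
\item[(iii)] $\int_Q\mu_x(A)\di x\le\gamma|A|/\delta$ for every Borel set $A$;
\item[(iv)] each $\mu_x$ is the image of the Lebesgue measure on $[0,1]^2$ under a continuous map $\Psi_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be the normalized area on $\Sph$. For $\theta\in\Sph$ and $\tau\in[0,1]$, use spherical coordinates with pole $\theta$. Let $\lambda_{\theta,\tau}$ be the image of $\lambda$ under the map which multiplies the colatitude by $\tau$ and preserves the longitude. Then $\lambda_{\theta,0}$ is the Dirac mass at $\theta$, while
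\begin{equation}\label{eq:forget}
\lambda_{\theta,1}=\lambda\qquad\text{for every $\theta$.}
\end{equation}
A rotation $R$ carries $\lambda_{\theta,\tau}$ to $\lambda_{R\theta,\tau}$. A rotation of least angle from $\theta$ to $\theta'$ moves each point of $\Sph$ by at most $|\theta-\theta'|$. Therefore
\begin{equation}\label{eq:lam}
\dw(\lambda_{\theta,\tau},\lambda_{\theta',\tau'})\le|\theta-\theta'|+\pi|\tau-\tau'|\,,\qquad
\int_{\Sph}\lambda_{\theta,\tau}\di\lambda(\theta)=\lambda\,.
\end{equation}
The second identity holds because its left-hand side is a rotation invariant probability measure.

Let $\Pi(\omega)=\omega/|\omega|_\infty$, a bi-Lipschitz map of $\Sph$ onto $\partial Q$. For $x\in\overline Q$ put
\[
r=|x|_\infty\,,\quad\theta=\frac x{|x|}\,,\quad\tau(r)=\min\{1,2-2r\}\,,\quad\zeta(r)=1-\frac\delta2(1-r)\,.
\]
Define $\mu_x$ as the image of $\lambda_{\theta,\tau(r)}$ under $\omega\mapsto\zeta(r)\Pi(\omega)$. By \eqref{eq:forget}, $\theta$ plays no role when $r\le1/2$; in particular the definition makes sense at $x=0$. The support is as stated, and (i) is clear.

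To prove (ii), suppose first that $|x|_\infty,|x'|_\infty\ge1/2$. Then $|\theta-\theta'|\le4|x-x'|$. In the remaining case, \eqref{eq:forget} allows us to use the same pole for both points. In either case (ii) follows from \eqref{eq:lam}, since $\tau$, $\zeta$ and $\Pi$ are Lipschitz with absolute constants.

Next, in the coordinates $x=r\Pi(\theta)$ the Lebesgue measure is comparable to $r^2\di r\di\lambda(\theta)$. By \eqref{eq:lam},
\[
\int_Q\mu_x(A)\di x\le\gamma\int_0^1\!\!\int_{\Sph}\mathbf 1_A\big(\zeta(r)\Pi(\omega)\big)\di\lambda(\omega)\di r\le\frac\gamma\delta|A|\,,
\]
where we used $\zeta'=\delta/2$ and $\zeta\ge1/2$. Finally, (iv) is obtained by assigning to $(u_1,u_2)\in[0,1]^2$ the colatitude $\tau(r)\arccos(1-2u_1)$ and the longitude $2\pi u_2$.
\end{proof}

\subsection{The covering graph}
Fix an absolute integer $\Lambda\ge\Lambda_0+2$. From now on $h$ ranges over the values such that
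\[
\ell:=\Lambda h\le\delta/100\,,\qquad 1/\ell\in\mathbb N\,.
\]
Divide $Q$ into cubic \emph{cells} of side $h$, each identified with its center $x$. Two cells are adjacent if they share a face. The half-open cubes $q+[0,\ell)^3$, $q\in\ell\ZZ^3$, will be called \emph{blocks}.

\begin{lemma}\label{l:cover}
There are an integer $N\ge h^{-2}$ and points $F(x,j)$, for every cell $x$ and $j=1,\dots,N$, with the following properties.
\begin{enumerate}
\item[(i)] $1-\delta/2-5\ell\le|F(x,j)|_\infty\le1-5\ell$.
\item[(ii)] For adjacent cells $x,y$ there is a permutation $\pi_{xy}=\pi_{yx}^{-1}$ of $\{1,\dots,N\}$ such that $|F(x,j)-F(y,\pi_{xy}(j))|\le\ell$ for all $j$.
\item[(iii)] If the cell $x$ has a face $S\subset\partial Q$, with center $x_S$, then $|F(x,j)-x_S|_\infty\le6\ell$ for all $j$.
\item[(iv)] Each block contains $F(x,j)$ for at most $M$ pairs $(x,j)$, where $M$ is an integer with $N\le M\le\gamma N/\delta$.
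\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many cells. Hence we can choose $n\ge1/h$ so large that every $\Psi_x$ oscillates by at most $h$ on squares of side $1/n$. Divide $[0,1]^2$ into $N=n^2$ such squares, and let $F^0(x,j)$ be the image under $\Psi_x$ of the center of the $j$-th one. The measure $\mu^N_x$ which gives mass $1/N$ to each $F^0(x,j)$ satisfies $\dw(\mu_x^N,\mu_x)\le h$. By Lemma \ref{l:retr}(ii),
\begin{equation}\label{eq:close}
\dw(\mu_x^N,\mu_y^N)\le\ell\,,\qquad\dw(\mu_x^N,\mu_{x'})\le\ell\,,
\end{equation}
whenever $y$ is adjacent to $x$ and $x'$ belongs to the closed cell $x$. Set $F=(1-5\ell)F^0$, so that (i) holds.

The first inequality in \eqref{eq:close} yields a doubly stochastic $N\times N$ matrix whose entry $(j,j')$ vanishes if $|F^0(x,j)-F^0(y,j')|>\ell$. (If some points coincide, split the mass equally among their indices.) By Birkhoff's theorem, this matrix is a convex combination of permutation matrices. Any one of them gives (ii); we make one choice for each unordered pair of cells.

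The second inequality in \eqref{eq:close}, with $x'=x_S$, gives $|F^0(x,j)-x_S|\le\ell$ and hence (iii). Finally, let $A$ be the image of a block under the dilation by $(1-5\ell)^{-1}$. By \eqref{eq:nbhd}, \eqref{eq:close} and Lemma \ref{l:retr}(iii), the number of pairs with $F^0(x,j)\in A$ is
\[
N\sum_x\mu_x^N(A)\le\frac N{h^3}\int_Q\mu_{x'}(A^\ell)\di x'\le\gamma\frac N\delta\,.\qedhere
\]
\end{proof}

The \emph{nodes} of our network are the pairs $\xi=(x,j)$. There are three kinds of \emph{lines}.
\begin{itemize}
\item A \emph{link} joins $(x,j)$ to $(y,\pi_{xy}(j))$, for each cell $y$ adjacent to $x$. Each link is counted once and is given an orientation.
\item A \emph{port} leaves $(x,j)$ for each face $S\subset\partial Q$ of the cell $x$.
\item One \emph{stub} leaves each node.
\end{itemize}
Ports and stubs have a free end. Thus each node carries seven lines: its stub and exactly one line for each face of its cell. There are at most $\gamma Nh^{-3}$ lines, and at most $\gamma Nh^{-2}$ of them are ports.

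\begin{remark}
The product of the permutations around an elementary square of the lattice need not be the identity. For this reason $F$ need not extend to a continuous map on any copy of the cube, and the topological obstruction does not apply.
\end{remark}

\subsection{Layout of the lines}

\begin{lemma}\label{l:route}
There is $\sigma>0$, with $\ell/\sigma\in14\mathbb N$ and
\begin{equation}\label{eq:sigma}
\gamma^{-1}\delta h^2/N\le\sigma^2\le\gamma h^2/N\,,
\end{equation}
such that the network can be drawn along the edges of the grid $\sigma\ZZ^3$ as follows.
\begin{enumerate}
\item[(i)] The nodes are disjoint horizontal segments of length $12\sigma$. The lines are disjoint simple polygons. A line meets the nodes only at the ends prescribed by the network, and it is vertical there.
\item[(ii)] Each line has at most seven segments, and its length lies in $[\ell,12\ell]$.
\item[(iii)] The drawing has distance at least $\delta/4$ from $K$. It lies in $Q$, except for the free ends of the ports.
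\item[(iv)] A port associated with $S$ ends on the face of $Q$ which contains $S$, within distance $\gamma h$ of $S$. Its last segment is normal to that face and has length at least $2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lceil\sqrt{21M}\,\rceil$, $m=\Gamma k$ and $\sigma=\ell/m$, where the absolute constant $\Gamma\in14\mathbb N$ will be chosen below. Then \eqref{eq:sigma} holds. In the rest of the proof coordinates are measured in units of $\sigma$, so that blocks have side $m$.

\emph{Nodes and masts.} Split $\{0,\dots,k-1\}^2$ into $21$ classes with at least $M$ elements each. Consider a block with corner $q$. To the nodes $\xi$ with $F(\xi)$ in this block, assign distinct pairs $(i_1,i_2)$ from the class numbered $q_3/m$ modulo $21$. The \emph{site} of $\xi$ is $(A,B)=(q_1+14i_1,q_2+14i_2)$. Draw $\xi$ as the segment
\[
[A,A+12]\times\{B\}\times\{q_3-2m\}\,.
\]
Reserve for the seven lines of $\xi$ the seven vertical \emph{masts}
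\[
\{A+2i\}\times\{B\}\times[q_3-10m,q_3+10m]\,,\qquad i=0,\dots,6\,.
\]
Two nodes with the same site have blocks whose heights differ by at least $21m$. Hence all masts are disjoint, all nodes are disjoint, and a node meets only its own masts. Both horizontal coordinates of a mast are even.

\emph{Lines.} A stub rises along its mast for a length $m$. A port directed to the top or to the bottom of $Q$ follows its mast up to that face. The mast is long enough, by Lemma \ref{l:cover}(iii).

Every other line is given an even \emph{level} $Z\in[q_3+2,q_3+m-2]$, where $q$ is the corner of the block of its first node. Consider a link whose masts have horizontal coordinates $(X,Y)$ and $(X',Y')$. It rises along the first mast to the height $Z$, follows the path
\begin{multline*}
(X,Y,Z)\to(X,Y+1,Z)\to(X'+1,Y+1,Z)\\
\to(X'+1,Y+1,Z+1)\to(X'+1,Y',Z+1)\to(X',Y',Z+1)\,,
\end{multline*}
and descends along the second mast. By Lemma \ref{l:cover}(ii), the corners of the two blocks differ by at most $m$ in each coordinate. So both nodes are below the height $Z$, and the length of the link is at most $11m+3$.

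A port directed to a face normal to the first axis rises to $(X,Y,Z)$, steps to $(X,Y+1,Z)$ and goes straight to the face. For a face normal to the second axis, it rises to $(X,Y,Z+1)$, steps to $(X+1,Y,Z+1)$ and goes straight to the face.

\emph{Choice of the levels.} The grid points of a line which are not on its masts lie on at most two horizontal segments, which we call \emph{tracks}. A track parallel to the first axis has even height and odd second coordinate. A track parallel to the second axis has odd height and odd first coordinate. Hence tracks meet no mast, and tracks of different directions do not meet. They meet no node either, since their heights are not multiples of $m$.

Two tracks parallel to the first axis can meet only under three conditions: their lines have the same level, their masts have the same second coordinate, and the blocks of these masts are within distance $30m$. In each block, at most $k$ nodes have a site with a given second coordinate. The same argument applies to the other direction, since the first coordinate of a mast determines that of its site. Therefore each line must have a level different from those of at most $\gamma k$ other lines, where $\gamma$ does not depend on $\Gamma$. There are $\Gamma k/2-1$ levels available. For a sufficiently large absolute $\Gamma$, we can choose the levels one line at a time.

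This proves (i), since grid paths with no common grid point are disjoint. By Lemma \ref{l:cover}(i), the blocks in use have distance at least $4\ell$ from $\partial Q$, and the nodes have distance at least $2\ell$. Together with Lemma \ref{l:cover}(iii), this gives (ii) and (iv). Every point of the drawing is within $15\ell$ of some $F(\xi)$ in the norm $|\cdot|_\infty$. Since $\ell\le\delta/100$, (iii) follows as well.
\end{proof}

\section{Derivation of the concentrated equations}\label{s:conc}

We now give the network a thickness. Around each node and each corner of a line we place a \emph{chamber}, namely its closed $\sigma/4$-neighborhood in the norm $|\cdot|_\infty$. The part of a line $e$ outside the chambers consists of segments. Their total length $L_e$ satisfies
\begin{equation}\label{eq:L}
\ell/2\le L_e\le12\ell\,.
\end{equation}
We replace each of these segments with a closed coaxial tube, whose cross-section is a square of side $w_e$. Let $s\in[0,L_e]$ be the length measured along the tubes of $e$ from its first node; it does not advance inside the chambers.

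As in \cite{AAGT}, the relevant quantities are the products of the coefficients and the cross-section. Set
\[
a_e=\frac{w_e^2}\rho\,,\qquad b_e=\beta w_e^2=\frac{a_e}{c^2}\,,\qquad C_e=b_eL_e\,.
\]
For links and ports we choose $w_e$ so that
\begin{equation}\label{eq:cond1}
\frac{a_e}{L_e}=\frac hN\,.
\end{equation}
Let $c_*=30\Lambda$. If $c\ge c_*$, then \eqref{eq:L} gives, for these lines,
\begin{equation}\label{eq:Ce}
C_e=\frac{hL_e^2}{c^2N}\le\frac{h^3}{6N}\,.
\end{equation}
This is the only restriction on the speed. It does not depend on $h$, because all the lines have length of order $h$. By \eqref{eq:Ce}, we can choose the width of the stub of each node $\xi$ so that its constant $C_e$, denoted by $C_\xi$, satisfies
\begin{equation}\label{eq:cond2}
C_\xi+\frac12\sum_{\text{links $e$ at $\xi$}}C_e=\frac{h^3}N\,,\qquad\text{whence}\qquad\frac{h^3}{2N}\le C_\xi\le\frac{h^3}N\,.
\end{equation}
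It follows that, for all three kinds of lines,
\begin{equation}\label{eq:ab}
a_e\ge\frac{h^2}{2N}\,,\qquad b_e\le\frac{2h^2}N\,.
\end{equation}
In particular $w_e^2\le2h^2/(\beta N)$. By \eqref{eq:sigma}, there is an absolute $\beta_*\ge1$ such that $w_e\le\sigma/4$ whenever $\beta\ge\beta_*/\delta$. From now on we assume \eqref{eq:cond}; note that then $1\le\beta\le1/\rho$.

Let $D_h$ be the interior of the union of $\R^3\setminus Q$, the chambers and the tubes, and let $G_h=D_h\cap Q$. By Lemma \ref{l:route}, $D_h$ is a labyrinth. Its pieces touch only along the end sections of the tubes, which we call \emph{mouths}.

The concentrated equations, for a pressure $P_e(s,t)$ and a flux $I_e(s,t)$ on each line, are
\begin{equation}\label{eq:line}
b_e\partial_tP_e+\partial_sI_e=0\,,\qquad\partial_tI_e+a_e\partial_sP_e=0\,.
\end{equation}
We call a family $(P,I)$ \emph{admissible} if it is affine in $s$, smooth in $t$, and satisfies the following conditions:
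\begin{itemize}
\item at each node, the seven pressures agree;
\item at each node, the seven outgoing fluxes have zero sum;
\item the flux vanishes at the free end of each stub.
\end{itemize}
Its defect in \eqref{eq:line} is measured by
\[
\mathcal R_e=\int_0^{L_e}\Big(\frac{|b_e\partial_tP_e+\partial_sI_e|^2}{b_e}+\frac{|\partial_tI_e+a_e\partial_sP_e|^2}{a_e}\Big)\di s\,.
\]

\begin{prop}\label{p:lift}
Every admissible family determines, linearly, a pair $\widehat W=(\widehat p,\widehat v)$ in $G_h$ with the following properties. The function $\widehat p$ is continuous and piecewise affine, and equals $P_e$ in the tubes of $e$. On each tube and chamber, $\widehat v$ belongs to $H(\Div)$. Its normal traces match across the inner mouths and vanish on the walls. On the outer mouth of a port $e$, its outward normal trace is $I_e(L_e,t)/w_e^2$. Moreover,
\begin{equation}\label{eq:lift}
\Res(\widehat W;G_h)^2\le\sum_e\mathcal R_e+\gamma\sigma\sum_e\Big(\frac{\max_s|\partial_tI_e|^2}{a_e}+\beta\sigma^2\max_s|\partial_tP_e|^2\Big)\,.
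\end{equation}
\end{prop}

\begin{proof}
In the tubes of $e$ take fields which are constant on the cross-sections:
\[
\widehat p=P_e(s,t)\,,\qquad\widehat v=w_e^{-2}I_e(s,t)\,\mathbf t\,,
\]
where $\mathbf t$ is the unit tangent in the direction of increasing $s$. Then
\[
\beta\partial_t\widehat p+\Div\widehat v=\frac{b_e\partial_tP_e+\partial_sI_e}{w_e^2}\,,\qquad
\rho\partial_t\widehat v+\nabla\widehat p=\frac{\partial_tI_e+a_e\partial_sP_e}{a_e}\,\mathbf t\,.
\]
So these tubes contribute exactly $\mathcal R_e$ to the squared residual.

In a chamber $B$, let $\widehat p$ be the common value of the pressure on its mouths. Let $g$ be the outward normal velocity on the mouths, extended by zero to $\partial B$. It has zero mean: at a corner because $I_e$ is continuous, and at a node by admissibility. Define $\widehat v$ in $B$ by Lemma \ref{l:flux}. Since this construction commutes with $\partial_t$,
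\begin{align*}
\Res(\widehat W;B)^2&=\beta|B||\partial_t\widehat p|^2+\rho\norm{\partial_t\widehat v}^2_{L^2(B)}\\
&\le\gamma\beta\sigma^3|\partial_t\widehat p|^2+\gamma\rho\sigma\sum_{\text{mouths of $B$}}\frac{|\partial_tI_e|^2}{w_e^2}\,.
\end{align*}
Each line meets at most eight chambers, and \eqref{eq:lift} follows.
\end{proof}

\section{Homogenization of the network}\label{s:hom}

Let $W^0\in C_c^\infty(\Om)^4$ and let $W=(p,v)$ be the free wave. Denote by $p_x(t)$ the mean of $p$ over the cell $x$. Let $\Phi_{xy}(t)$ be the flux of $v$ from $x$ into an adjacent cell $y$, and let $\Phi_S(t)$ be its outward flux through a cell face $S\subset\partial Q$. A prime denotes the time derivative.

Integrating $\partial_tp+\Div v=0$ over a cell, we obtain
\begin{equation}\label{eq:bal}
h^3p_x'+\sum_y\Phi_{xy}+\sum_S\Phi_S=0\,,
\end{equation}
where the sums run over the six faces of $x$. The equation $\partial_tv=-\nabla p$ and Taylor's formula give
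\begin{equation}\label{eq:tay}
|\Phi_{xy}'+h(p_y-p_x)|\le\gamma h^3\Theta\,,\qquad|\Phi_{xy}'|,\,|\Phi_S'|\le h^2\Theta\,.
\end{equation}
We also have $|p_x'|,|p_x''|\le\Theta$ and $|p_y'-p_x'|\le h\Theta$.

We give the pressure $p_x$ to all the $N$ nodes over $x$, wherever they are located, and we divide the fluxes equally among them. Precisely, on a link $e$ from $(x,j)$ to $(y,j')$, let $P_e$ and $I_e$ be the affine functions with
\begin{alignat*}2
P_e(0)&=p_x\,,&\qquad I_e(0)&=\Phi_{xy}/N+C_e\,p_x'/2\,,\\
P_e(L_e)&=p_y\,,&\qquad I_e(L_e)&=\Phi_{xy}/N-C_e\,p_y'/2\,.
\end{alignat*}
On the stub and on the ports of a node $\xi=(x,j)$, set $P_e=p_x$ and
\begin{alignat*}2
I_e&=C_\xi\,p_x'\,(1-s/L_e)&\qquad&\text{on the stub,}\\
I_e&=\Phi_S/N&\qquad&\text{on the port associated with $S$.}
\end{alignat*}

\begin{lemma}\label{l:res}
This family is admissible, and the pair given by Proposition \ref{p:lift} satisfies
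$\Res(\widehat W;G_h)^2\le\gamma\,(h/\rho)\,\Theta^2$.
\end{lemma}

\begin{proof}
Only the balance of the fluxes needs to be checked for admissibility. Whatever the orientation of a link between $x$ and $y$, the flux which leaves the node over $x$ along it is $\Phi_{xy}/N+C_ep_x'/2$. Each node has exactly one line for each face of its cell. Hence, by \eqref{eq:cond2}, the total outgoing flux is $1/N$ times the left-hand side of \eqref{eq:bal}.

On a link, \eqref{eq:cond1}, \eqref{eq:Ce} and \eqref{eq:tay} give
\[
b_e\partial_tP_e+\partial_sI_e=b_e\Big(\frac s{L_e}-\frac12\Big)(p_y'-p_x')\,,\qquad
|\partial_tI_e+a_e\partial_sP_e|\le\gamma\frac{h^3}N\Theta\,.
\]
On a stub the first expression vanishes, and the second obeys the same bound. By \eqref{eq:L} and \eqref{eq:ab}, $\mathcal R_e\le\gamma h^5\Theta^2/N$ for links and stubs. For a port,
\[
\mathcal R_e=C_e|p_x'|^2+\frac{L_e}{a_e}\frac{|\Phi_S'|^2}{N^2}\le\gamma\frac{h^3}N\Theta^2\,.
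\]
Counting the lines of each kind, we find $\sum_e\mathcal R_e\le\gamma(h^2+h)\Theta^2$.

On every line, $|\partial_tI_e|\le\gamma h^2\Theta/N$ and $|\partial_tP_e|\le\Theta$. By \eqref{eq:ab} and \eqref{eq:sigma}, the last term in \eqref{eq:lift} is at most
\[
\gamma\sigma\,\frac N{h^3}\,(1+\beta)\frac{h^2}N\,\Theta^2=\gamma(1+\beta)\frac\sigma h\,\Theta^2\,.
\]
Finally, $\sigma/h\le\gamma N^{-1/2}\le\gamma h$ and $1\le\beta\le1/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We join the pair $\widehat W$ in $G_h$ to the free wave in $\Om$ by means of two correctors.

\emph{The pressure.} Consider a port $e$ leaving a node over $x$. Its last tube has length at least $\ell$. Let $\chi$ be the function which is affine along this tube, equals $0$ at its inner end and equals $1$ on $\partial Q$. In the tube we replace $\widehat p=p_x$ with
\[
\widetilde p=p_x+\chi\,(p-p_x)\,.
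\]
Set $\widetilde p=\widehat p$ in the rest of $G_h$, and $\widetilde p=p$ in $\Om$. Then $\widetilde p$ is continuous and belongs to $H^1(D_h)$.

The tube lies in $\overline Q$, within distance $\gamma h$ of $x$, so $|p-p_x|\le\gamma h\Theta$ there. Hence the gradient and the time derivative of the corrector are bounded by $\gamma\Theta$. The squared residual of these correctors is at most
\begin{equation}\label{eq:pc}
\gamma\Theta^2\sum_{\text{ports}}(a_e+b_e)L_e\le\gamma h\Theta^2\,.
\end{equation}

\emph{The velocity.} Let $\nu$ be the outer normal to $Q$. For each cell face $S\subset\partial Q$, let $\Sigma_e$ be the outer mouths of the $N$ ports associated with $S$. Put
\[
g_S=\sum_e\frac{\Phi_S}{Nw_e^2}\,\mathbf 1_{\Sigma_e}-(v\cdot\nu)\,\mathbf 1_S\,.
\]
This function has zero mean. Since $w_e^2=\rho a_e\ge\rho h^2/(2N)$,
\[
\norm{g_S}^2_{L^2(\partial Q)}\le\gamma\,\frac{h^2}\rho\max_{\partial Q}|v|^2\,.
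\]
By Lemma \ref{l:route}(iv), $g_S$ is supported in one face of $Q$, within distance $\gamma h$ of $S$. Let $B_S$ be a cube of side $\gamma h$ on the outer side of the plane of that face, whose base is centered at $x_S$ and contains the support of $g_S$. Lemma \ref{l:flux} gives a divergence-free field $z_S$ in $B_S$, with $z_S\cdot\nu=g_S$ on the base and zero normal trace on the other faces. Extend it by zero to $\Om$ and set $z=\sum_Sz_S$.

The field $z$ is divergence free in $\Om$. There are at most $\gamma h^{-2}$ cubes $B_S$, and their overlap is bounded by $\gamma$. The construction is linear and $\partial_tv=-\nabla p$, so
\begin{equation}\label{eq:vc}
\norm z^2_{L^2(\Om)}\le\gamma\frac h\rho\max_{\partial Q}|v|^2\,,\qquad
\norm{\partial_tz}^2_{L^2(\Om)}\le\gamma\frac h\rho\,\Theta^2\,.
\end{equation}
Set $\widetilde v=v+z$ in $\Om$ and $\widetilde v=\widehat v$ in $G_h$. The normal traces of $\widetilde v$ now match across all the mouths and vanish on all the walls, including the rest of $\partial Q$. The traces of a function in $H^1(D_h)$ agree on the two sides of a mouth. Thus Green's formula, applied on $\Om$ and on each box, shows that $\widetilde v\in H(\Div;D_h)$ and that \eqref{eq:wall} holds.

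\emph{Conclusion.} The pair $\widetilde W=(\widetilde p,\widetilde v)$ has the regularity required in \eqref{eq:duh}. Since $W^0$ vanishes near $\overline Q$, we have $\widetilde W(0)=W^0$. In $\Om$ the only residual is $\partial_tz$. By Lemma \ref{l:res}, \eqref{eq:pc} and \eqref{eq:vc},
\begin{equation}\label{eq:tot}
\Res(\widetilde W;D_h)\le\gamma\sqrt{h/\rho}\;\Theta\,.
\end{equation}
Moreover, $\widetilde W-W=(0,z)$ in $\Om$, and $\max_{\partial Q}|v(t)|\le\gamma\int_\R\Theta$ for all $t$. Hence \eqref{eq:duh}, \eqref{eq:vc} and \eqref{eq:tot} give \eqref{eq:rate}.

The labyrinths do not depend on $W^0$, and both evolutions are isometric. Therefore \eqref{eq:cloak} extends by density to all of $L^2(\Om)^4$.
\end{proof}

\begin{remark}
The network has many other motions, in which the nodes over one cell carry different pressures. We never need to describe them. Conditions \eqref{eq:cond1} and \eqref{eq:cond2} are the same on all the sheets, and \eqref{eq:duh} shows that a wave coming from outside gives these motions a vanishing amount of energy.
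\end{remark}

\section{Other materials}\label{s:other}

\subsection{Slow or poorly compressible fluids: proof of Theorem \ref{t:nec}}
Let $D_h$ be any cloak, and write $W_h=(p_h,v_h)$ and $G_h=D_h\cap Q$.

\emph{The speed.} Put $\bar c=\max\{1,c\}$, fix $\eps>0$, and let $B_\pm$ be the balls of radius $\eps$ centered at $(0,0,\pm(1+2\eps))$. Take zero initial velocity, and an initial pressure in $C_c^\infty(B_-)$ which is nonzero and radial about the center of $B_-$. By the explicit formula for radial waves, the free pressure does not vanish identically in $B_+$ at the time $T=2+4\eps$.

Let $\phi$ be the distance from $B_-$ measured along paths in $\R^3\setminus K$, truncated at a large constant. A path from $B_-$ to $B_+$ crosses the plane $x_3=0$ at distance at least $1-\delta$ from the origin. Hence
\[
\phi\ge2\sqrt{1+(1-\delta)^2}-2\eps\qquad\text{in $B_+$.}
\]
Let $E_h=\beta_Dp_h^2+\rho_D|v_h|^2$. We have $|\nabla\phi|\le1$ and $2|p_h||v_h|\le\bar cE_h$. Thus, for $\kappa>0$,
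\[
\frac{\mathrm d}{\mathrm dt}\int_{D_h}e^{\kappa\phi}E_h\di x=2\kappa\int_{D_h}e^{\kappa\phi}p_h\,v_h\cdot\nabla\phi\di x\le\kappa\bar c\int_{D_h}e^{\kappa\phi}E_h\di x\,.
\]
Integrating and letting $\kappa\to\infty$, we see that $W_h(T)=0$ where $\phi>\bar cT$. Because of \eqref{eq:cloak}, we must have $\bar c\,(2+4\eps)\ge2\sqrt{1+(1-\delta)^2}-2\eps$. Letting $\eps\to0$ gives $\bar c\ge\sqrt{1+(1-\delta)^2}>1$. In particular $\bar c=c$.

\emph{The compressibility.} Let $\psi\in C_c^\infty(\R^3)$ equal $1$ near $\overline Q$. Let $u$ solve the wave equation with $u(T)=0$ and $\partial_tu(T)=\psi$. The pair $(p,v)=(\partial_tu,-\nabla u)$ is a free wave. If $T$ is large, it vanishes near $\overline Q$ at time $0$, by Huygens' principle. At time $T$ it equals $(1,0)$ in $Q$.

By \eqref{eq:ac} and \eqref{eq:wall},
\[
\frac{\mathrm d}{\mathrm dt}\int_{D_h}\beta_D\,\psi\,p_h\di x=\int_{\Om}v_h\cdot\nabla\psi\di x\,,
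\]
and the analogous identity holds for the free wave. Using \eqref{eq:cloak}, we deduce that $\int_{G_h}\beta p_h(T)\to|Q|$. Conservation of energy and \eqref{eq:cloak} also give $\int_{G_h}E_h(T)\to|Q|$. On the other hand,
\[
\Big(\int_{G_h}\beta p_h(T)\di x\Big)^2\le\beta\,|Q\setminus K|\int_{G_h}E_h(T)\di x\,.
\]
Therefore $|Q|\le\beta|Q\setminus K|\le3\delta\beta|Q|$. \qed

\subsection{Penetrable walls: proof of Theorem \ref{t:pen}}
By density it suffices to consider $W^0\in C_c^\infty(\Om)^4$. We extend to $\R^3$ the pair $\widetilde W$ of Section \ref{s:hom}. The velocity is extended by zero; by \eqref{eq:wall}, it then belongs to $H(\Div;\R^3)$.

The set $X_h=\overline{G_h}\cup\partial Q$ is a finite union of closed, possibly flat, boxes. The functions $\widetilde p$ and $\partial_t\widetilde p$, taken equal to $p$ and $\partial_tp$ on $\partial Q$, are continuous on $X_h$ and Lipschitz on each box. Hence they are Lipschitz on $X_h$, with norms at most $C(h)\Theta_0$. Here $\Theta_0=\Theta+\max_{\overline Q}|p|$, and $C(h)$ denotes a constant depending only on the labyrinth.

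Apply Whitney's linear extension operator for Lipschitz functions \cite[Chapter VI]{St}, and multiply by a cut-off function equal to $1$ on $X_h$ and to $0$ on $K$. This defines $\widetilde p$ in all of $Q$, and now $\widetilde p\in H^1(\R^3)$.

The extended pair vanishes in $K$, so it has no residual there, whatever the medium. In the walls its squared residual is
\[
\eps_h\int_{Q\setminus(D_h\cup K)}\big(|\partial_t\widetilde p|^2+|\nabla\widetilde p|^2\big)\di x\le\eps_h\,C(h)\,\Theta_0^2\,.
\]
Choose $\eps_h$ so that $\eps_hC(h)\le h$. The function $\Theta_0$ has compact support, and \eqref{eq:duh} holds for the system in $\R^3$. Together with \eqref{eq:tot}, this shows that the solution differs from $\widetilde W$, in the energy norm and at all times, by at most $\gamma\sqrt{h/\rho}\int_\R\Theta_0$. Both assertions now follow from \eqref{eq:vc} and from $\widetilde W=0$ in $K$. \qed

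\begin{thebibliography}{99}

\bibitem{Al}
P.~Alitalo, O.~Luukkonen, L.~Jylh\"a, J.~Venermo, and S.~A. Tretyakov.
Transmission-line networks cloaking objects from electromagnetic fields.
{\em IEEE Trans. Antennas Propag.}, 56:416--424, 2008.

\bibitem{AAGT}
M.~Amar, D.~Andreucci, R.~Gianni, and C.~Timofte.
Concentration and homogenization in electrical conduction in heterogeneous media involving the Laplace--Beltrami operator.
{\em Calc. Var. Partial Differential Equations}, 59, 2020.

\bibitem{AKLL}
H.~Ammari, H.~Kang, H.~Lee, and M.~Lim.
Enhancement of near-cloaking. Part II: the Helmholtz equation.
{\em Comm. Math. Phys.}, 317:485--502, 2013.

\bibitem{CMW}
M.~Cassier, G.~W. Milton, and A.~Welters.
Broadband quasistatic passive cloaking: bounds and limitations in the near-field regime.
arXiv:2601.02169, 2026.

\bibitem{CC}
H.~Chen and C.~T. Chan.
Acoustic cloaking in three dimensions using acoustic metamaterials.
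{\em Appl. Phys. Lett.}, 91:183518, 2007.

\bibitem{GL}
E.~Gemida and M.~Lim.
Cloaking laminate design based on GPT-vanishing structures.
arXiv:2601.17932, 2026.

\bibitem{GKLU}
A.~Greenleaf, Y.~Kurylev, M.~Lassas, and G.~Uhlmann.
Isotropic transformation optics: approximate acoustic and quantum cloaking.
{\em New J. Phys.}, 10:115024, 2008.

\bibitem{GLU}
A.~Greenleaf, M.~Lassas, and G.~Uhlmann.
On nonuniqueness for Calder\'on's inverse problem.
{\em Math. Res. Lett.}, 10:685--693, 2003.

\bibitem{KOVW}
R.~V. Kohn, D.~Onofrei, M.~S. Vogelius, and M.~I. Weinstein.
Cloaking via change of variables for the Helmholtz equation.
{\em Comm. Pure Appl. Math.}, 63:973--1016, 2010.

\bibitem{KB}
A.~N. Kolmogorov and Ya.~M. Barzdin.
On the realization of networks in three-dimensional space.
{\em Problemy Kibernetiki}, 19:261--268, 1967.

\bibitem{KZ}
P.~Kuchment and H.~Zeng.
Convergence of spectra of mesoscopic systems collapsing onto a graph.
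{\em J. Math. Anal. Appl.}, 258:671--700, 2001.

\bibitem{LN}
J.~R. Lee and A.~Naor.
Extending Lipschitz functions via random metric partitions.
{\em Invent. Math.}, 160:59--95, 2005.

\bibitem{LT}
U.~Leonhardt and T.~Tyc.
Broadband invisibility by non-Euclidean cloaking.
{\em Science}, 323:110--112, 2009.

\bibitem{Mi}
D.~A.~B. Miller.
On perfect cloaking.
{\em Opt. Express}, 14:12457--12466, 2006.

\bibitem{NV}
H.-M. Nguyen and M.~S. Vogelius.
Approximate cloaking for the full wave equation via change of variables.
{\em SIAM J. Math. Anal.}, 44:1894--1924, 2012.

\bibitem{No}
A.~N. Norris.
Acoustic cloaking theory.
{\em Proc. R. Soc. A}, 464:2411--2434, 2008.

\bibitem{Oh}
S.~Ohta.
Extending Lipschitz and H\"older maps between metric spaces.
{\em Positivity}, 13:407--425, 2009.

\bibitem{PSS}
J.~B. Pendry, D.~Schurig, and D.~R. Smith.
Controlling electromagnetic fields.
{\em Science}, 312:1780--1782, 2006.

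\bibitem{PTL}
J.~Perczel, T.~Tyc, and U.~Leonhardt.
Invisibility cloaking without superluminal propagation.
{\em New J. Phys.}, 13:083007, 2011.

\bibitem{St}
E.~M. Stein.
{\em Singular Integrals and Differentiability Properties of Functions}.
Princeton University Press, 1970.

\end{thebibliography}

\end{document}
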